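\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\AT}{AT}
\DeclareMathOperator{\val}{val}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Every simple graph is $(\Delta+O(1))$-edge-choosable\\ and totally $(\Delta+O(1))$-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

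\begin{abstract}
Vizing conjectured in 1976 that the edges of a simple graph of maximum degree $\Delta$ can be properly colored from arbitrary lists of $\Delta+1$ colors. For total coloring, lists of $\Delta+2$ colors are expected to suffice. Molloy and Reed proved in 2000 that both statements hold with $\Delta+O(\sqrt{\Delta}\log^4\Delta)$ colors. We prove that they hold with $\Delta+C$ colors, where $C$ is an absolute constant. In the edge case, we obtain this bound for the Alon--Tarsi number of the line graph.
\end{abstract}

\section{Introduction}

Suppose that each edge of a graph $G$ comes with a list of $k$ colors. If, whatever the lists, one can pick a color in each of them so that edges with a common endpoint get distinct colors, then $G$ is \emph{$k$-edge-choosable}. The least such $k$ is written $\chi'_\ell(G)$. Giving lists to the vertices as well, and asking for distinct colors on all adjacent or incident elements, defines total choosability and the parameter $\chi''_\ell(G)$. With identical lists one recovers the chromatic index $\chi'(G)$ and the total chromatic number $\chi''(G)$.

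All four parameters are at least the maximum degree $\Delta$. For simple graphs, the two ordinary ones exceed it by a bounded amount: $\chi'\le\Delta+1$ by Vizing's theorem, and $\chi''\le\Delta+O(1)$ by a theorem of Molloy and Reed~\cite{MRtotal}. Two long-standing conjectures predict the same behavior for lists.

\begin{conjecture}[Vizing~\cite{Vizing}]\label{conj:edge}
If $G$ is simple, then $\chi'_\ell(G)\le\Delta(G)+1$.
\end{conjecture}

\begin{conjecture}[see~\cite{BPS}]\label{conj:total}
If $G$ is simple, then $\chi''_\ell(G)\le\Delta(G)+2$.
\end{conjecture}

Conjecture~\ref{conj:edge} would follow from the List Edge Coloring Conjecture, which asserts that $\chi'_\ell=\chi'$. The analogous equality $\chi''_\ell=\chi''$ was recently refuted by Noel~\cite{Noel}, who asked how large the difference can be.

Exact bounds are known in special classes. Galvin~\cite{Galvin} settled bipartite graphs. Algebraic methods have been successful for regular planar graphs of class~1~\cite{EG} and for complete graphs~\cite{HJ,Jafari}. For planar graphs, discharging gives $\chi'_\ell=\Delta$ when $\Delta\ge12$~\cite{BKW}. It also gives both conjectures when $\Delta\ge8$, by results of Bonamy~\cite{Bonamy} and of Bonamy, Pierron and Sopena~\cite{BPS}. The latter paper is our starting point.

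For arbitrary graphs, the strongest bounds we know of come from the semi-random method. They are collected in Table~\ref{tab}. Each of them carries over to total coloring because $\chi''_\ell\le\chi'_\ell+2$: color the vertices greedily, then delete two colors from the list of each edge.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|}
\hline
$(1+o(1))\Delta$ & Kahn~\cite{Kahn}\\
$\Delta+O(\Delta^{2/3}\sqrt{\log\Delta})$ & H\"aggkvist and Janssen~\cite{HJ}\\
$\Delta+O(\Delta^{1/2}\log^4\Delta)$ & Molloy and Reed~\cite{MRlist}\\
\hline
$\Delta+O(1)$ & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Upper bounds on $\chi'_\ell$ for all simple graphs}\label{tab}
\end{table}

We establish both conjectures up to an additive constant. Let $\AT'(G)$ be the Alon--Tarsi number of the line graph of $G$, whose definition is recalled in Section~\ref{sec:overview}.

\begin{theorem}\label{thm:main}
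There is an absolute constant $C$ such that every simple graph $G$ satisfies
\[\chi'_\ell(G)\le\AT'(G)\le\Delta(G)+C.\]
More generally, the bound $\Delta(G)+C\mu$ holds for loopless multigraphs of maximum multiplicity $\mu$.
\end{theorem}

\begin{corollary}
Every simple graph of maximum degree $\Delta$ is totally $(\Delta+C+2)$-choosable. In particular, the differences $\chi'_\ell-\chi'$ and $\chi''_\ell-\chi''$ are bounded over all simple graphs.
\end{corollary}

By a theorem of Schauz~\cite{Schauz}, Theorem~\ref{thm:main} also holds for online list edge coloring. A triangle with edges of multiplicity $\mu$ shows that a term linear in $\mu$ is necessary. Our constant is very large, and Conjectures~\ref{conj:edge} and~\ref{conj:total} themselves remain open.

\subsection*{Organization of the paper}

Section~\ref{sec:overview} introduces \emph{circular families} of bipartite graphs and splits Theorem~\ref{thm:main} into an algebraic statement and a decomposition statement. The algebraic one, proved in Section~\ref{sec:algebra}, says that a circular family costs two extra colors, however many members it has. The lists play no role after that point. Section~\ref{sec:rounding} provides two rounding tools. In Section~\ref{sec:extract} we cover almost all edges of a regular graph with three circular families, and in Section~\ref{sec:absorb} we absorb the remaining edges.

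\section{Proof overview}\label{sec:overview}

\subsection{Notation}

Graphs are finite and simple unless we call them multigraphs. Subgraphs are spanning and are identified with their edge sets, unless we call them induced. For a multigraph $G$ with linearly ordered edges, put
\[P_G=\prod_{v\in V(G)}\ \prod_{\substack{e,f\ni v\\ e<f}}(x_f-x_e).\]
We let $\AT'(G)$ be the least $k$ such that $P_G$ has a monomial with non-zero coefficient and all exponents smaller than $k$. For simple $G$, the polynomial $P_G$ is the graph polynomial of the line graph. In general it is a multiple of that polynomial. The Combinatorial Nullstellensatz~\cite{AT} gives $\chi'_\ell(G)\le\AT'(G)$.

\subsection{Circular families}

A \emph{block} is a simple bipartite subgraph $B$ together with a positive integer, its \emph{capacity}, which is at least $\Delta(B)$. A block is \emph{prime} if its capacity is $p-1$ for a prime $p$. For example, a matching with capacity $1$ is a prime block.

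Edge-disjoint blocks $B_1,\dots,B_m$ form a \emph{circular family} if there are an integer $N\ge1$, a labeling $\theta:V(G)\to\{0,\dots,N-1\}$ and pairwise disjoint intervals $J_1,\dots,J_m$ of $\{0,\dots,N-1\}$ such that
\[(\theta_u+\theta_v)\bmod N\in J_j\qquad\text{for every edge $uv$ of $B_j$.}\]
A single block is a circular family, with $N=1$.

\begin{theorem}\label{thm:algebra}
Suppose that the edges of a multigraph $G$ are partitioned into prime blocks of total capacity $r$, and that these blocks can be grouped into $t$ circular families. Then $\AT'(G)\le r+2t$.
\end{theorem}

\begin{theorem}\label{thm:decomp}
There is an absolute constant $C_0$ such that the edges of every simple graph of maximum degree $\Delta$ can be partitioned into prime blocks of total capacity at most $\Delta+C_0$, grouped into at most $C_0$ circular families.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
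For simple graphs, combine the two theorems. For a multigraph, order the vertices and replace each edge $uv$ with $u<v$ by an edge $u^+v^-$. This gives a bipartite multigraph. By de Werra's theorem~\cite{deWerra}, its edges split into $\mu$ classes that share, as equally as possible, the edges at each vertex and the edges between each pair of vertices. Thus $G$ is the union of $\mu$ simple graphs of maximum degree at most $\Delta/\mu+2$. Apply Theorem~\ref{thm:decomp} to each of them, then Theorem~\ref{thm:algebra} to $G$.
\end{proof}

\section{Algebraic techniques}\label{sec:algebra}

\subsection{Signed colorings of a block}

The \emph{sign} of a proper edge coloring $\varphi$ with integer colors is the sign of $P_G$ at the point $(\varphi(e))_e$. The \emph{palette} of a vertex is the set of colors on its edges. Signed counts of colorings are a classical way to compute coefficients of $P_G$, see~\cite{EG}. The following lemma rests on a congruence of Glynn~\cite{Glynn}, whose proof we include in the case we need.

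\begin{lemma}\label{lem:glynn}
Let $B$ be a block of capacity $p-1$, with $p$ prime. There are sets $S_v\subseteq\{1,\dots,p-1\}$ such that the signs of the proper edge colorings of $B$ with palette $S_v$ at each vertex $v$ have a non-zero sum.
\end{lemma}

\begin{proof}
First let $B$ be $(p-1)$-regular with sides of size $n$. Let $X$ be its biadjacency matrix, with a variable $x_e$ for each edge. Over $\F_p$,
\[(\det X)^{p-1}=\sum_{z\in\F_p^n}\prod_{i=1}^n\bigl(1-(Xz)_i^{p-1}\bigr).\]
Indeed, at every point both sides equal $|\ker X|$ modulo $p$, and both have degree at most $p-1$ in each variable. On the right, the coefficient of $\prod_e x_e$ is $(-(p-1)!)^n\sum_z\prod_j z_j^{p-1}\ne0$. On the left, it is $\sum_\varphi\prod_c\sgn(M_c)$. Here $\varphi$ ranges over the proper $(p-1)$-edge-colorings, and the perfect matching $M_c=\varphi^{-1}(c)$ is viewed as a permutation.

We claim that $\prod_c\sgn(M_c)=\pm\sgn(\varphi)$, with a sign independent of $\varphi$. Consider the bijection $(v,e)\mapsto(v,\varphi(e))$ from incidences to vertex--color pairs. When both sets are sorted by vertex first, its sign is $\sgn(\varphi)$. Sorting incidences by edge first, and pairs by color first, changes this by a fixed factor. Each edge now occupies two consecutive positions, so the edges can be permuted without affecting the sign. Grouping them by color proves the claim, and hence the lemma in the regular case.

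In general, add vertices and edges to $B$ to obtain a $(p-1)$-regular simple bipartite graph. Group its colorings by their restriction to the new edges. Some group has a non-zero signed count. Restricted to $B$, this group consists of all colorings with certain prescribed palettes, and restriction multiplies all their signs by the same factor.
\end{proof}

\subsection{Combining the blocks}

If we give the blocks disjoint sets of colors, the signed count in $G$ need not be the product of the counts in the blocks. Other partitions of $E(G)$ with the same degrees also contribute. We eliminate them by putting small integer weights on the edges. Using a cyclic labeling and a bounded surplus of colors to force uniqueness is an idea inspired by the work of H\"aggkvist and Janssen~\cite{HJ} on complete graphs.

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
List the blocks as $B_1,\dots,B_m$, family after family, and by increasing intervals within a family. Order the edges block after block. For an edge $e=uv$ of the $i$-th family, which has parameters $N$ and $\theta$, set
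\[w_e=\begin{cases}2i&\text{if }\theta_u+\theta_v<N,\\ 2i-1&\text{otherwise.}\end{cases}\]

\emph{Step 1: the weights determine the partition.} Let $E_1,\dots,E_m$ be a partition of $E(G)$ such that each $E_j$ has the same degrees and the same total weight as $B_j$. We show that $E_j=B_j$ for all $j$.

Fix $j$, and suppose that $B_j$ belongs to the $i$-th family, with parameters $N,\theta$ and interval $J$. Using these parameters, define for \emph{every} edge $e=uv$ of $G$
\[\val(e)=\theta_u+\theta_v+Nw_e.\]
In the $i$-th family, $\val(e)=2iN+((\theta_u+\theta_v)\bmod N)$. In earlier families $\val(e)<2iN$, and in later ones $\val(e)\ge(2i+1)N$. Hence $B_1\cup\dots\cup B_j$ is exactly the set of edges of value at most $2iN+\max J$. The set $E_1\cup\dots\cup E_j$ has the same size and the same total value, so the two sets coincide. This holds for every $j$, as required.

\emph{Step 2: a non-zero weighted count.} Split $\{1,\dots,r\}$ into consecutive intervals $I_1,\dots,I_m$ whose sizes are the capacities. Apply Lemma~\ref{lem:glynn} to $B_j$ with the colors of $I_j$, and let $\sigma_j\ne0$ be the resulting signed count. Let $S_v$ be the union of the $m$ palettes obtained at $v$, so that $|S_v|=d(v)$. Let $\Omega$ be the set of proper edge colorings of $G$ with palettes $S_v$, and put
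\[W(z_1,\dots,z_r)=\sum_{\varphi\in\Omega}\sgn(\varphi)\prod_e z_{\varphi(e)}^{w_e}.\]
Substitute $z_c=y_j$ for $c\in I_j$. By Step 1, a coloring contributes to the monomial $\prod_j y_j^{w(B_j)}$ exactly when it colors each $B_j$ from $I_j$. The coefficient of this monomial is therefore $\prod_j\sigma_j$. So $W$ is not the zero polynomial, and we can fix real numbers $z_1<\dots<z_r$ with $W(z)\ne0$.

\emph{Step 3: extracting a monomial.} Let $\Pi(x)=\prod_c(x-z_c)$, and for $e=uv$ let
\[h_e(x)=x^{w_e}\prod_{c\notin S_u}(x-z_c)\prod_{c\notin S_v}(x-z_c).\]
Consider the following sum over all maps $\varphi:E(G)\to\{1,\dots,r\}$:
\begin{equation}\label{eq:sum}
\sum_\varphi P_G\bigl((z_{\varphi(e)})_e\bigr)\prod_e\frac{h_e(z_{\varphi(e)})}{\Pi'(z_{\varphi(e)})}.
\end{equation}
The term of $\varphi$ vanishes unless $\varphi\in\Omega$. For $\varphi\in\Omega$, it is $\sgn(\varphi)\prod_ez_{\varphi(e)}^{w_e}$ times a non-zero number that depends only on the palettes. Thus~\eqref{eq:sum} is a non-zero multiple of $W(z)$.

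By Lagrange interpolation, $\sum_c g(z_c)/\Pi'(z_c)=0$ whenever $\deg g<r-1$. Consequently $P_G$ contains a monomial $\prod_e x_e^{a_e}$ such that, for every $e=uv$,
\[a_e\ge r-1-\deg h_e=d(u)+d(v)-r-1-w_e.\]
Replacing every variable by its inverse and multiplying by $\prod_{e=uv}x_e^{d(u)+d(v)-2}$ turns $P_G$ into $\pm P_G$. So $P_G$ also contains the monomial with exponents $d(u)+d(v)-2-a_e\le r-1+w_e<r+2t$.
\end{proof}

\section{Rounding techniques}\label{sec:rounding}

\subsection{Rounding in bipartite graphs}

\begin{lemma}\label{lem:flow}
Let $B_1,\dots,B_m$ be edge-disjoint bipartite graphs on a common vertex set, with edge weights in $[0,1]$. Let $y_j(v)$ be the weighted degree of $v$ in $B_j$. There are subgraphs $B_j'\subseteq B_j$ such that $d_{B'_j}(v)\le\lceil y_j(v)\rceil$ for all $j$ and $v$, and $\sum_jd_{B_j'}(v)\ge\sum_jy_j(v)-2$ for all $v$.
\end{lemma}

\begin{proof}
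Fix a left side and a right side in each $B_j$. For each vertex $v$, consider the sets of edges of $B_j$ with left end $v$, together with their union over $j$. These sets form a laminar family, and the right ends give a second one. The incidence matrix of the union of two laminar families is totally unimodular. Hence the weights can be rounded to $0$ or $1$ so that the total on each of these sets is rounded up or down.
\end{proof}

\subsection{Vector balancing}

Our second tool rounds many choices at once, with an error that does not depend on the number of constraints. We derive it from the key lemma in the recent proof of the Koml\'os conjecture by Guo, Fang and Lu~\cite{GFL}, as simplified by Karingula and Lovett. We write $\dtv$ for total variation distance.

\begin{lemma}[{\cite[Lemma 1.4]{KL}}]\label{lem:KL}
Let $X$ be a finitely supported random vector in a Euclidean space, and let $v_1,\dots,v_n$ satisfy $\dtv(X,X+6v_i)\le1/3$. Then there are signs $\epsilon_i\in\{\pm1\}$ such that $\E X+\sum_i\epsilon_iv_i$ lies in the convex hull of the support of $X$.
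\end{lemma}

Suppose instead that $X$ has a symmetric density supported on a compact convex set $\cK$, and that $\dtv(X,X+6v_i)<1/3$ for all $i$. Then some signed sum of the $v_i$ lies in $\cK$. Indeed, perturb the $v_i$ to rational vectors, round $X$ to a fine grid containing them, apply Lemma~\ref{lem:KL} and pass to the limit.

\begin{lemma}\label{lem:balance}
Let $\lambda\ge1$ and let $Z$ be a standard Gaussian vector in a Euclidean space. Let $(p_a)$ be a finite family of seminorms such that $\max_ap_a$ is a norm, $p_a\le\|\cdot\|_2$ and $\E p_a(Z)\le\lambda$. Let $v_1,\dots,v_n$ satisfy $\|v_i\|_2\le1$ and $\sum_ap_a(v_i)\le e^{\lambda^2}$. Then for every $t\in[0,1]^n$ there is $t'\in\{0,1\}^n$ such that
\[p_a\Bigl(\sum_i(t_i'-t_i)v_i\Bigr)\le144\lambda\qquad\text{for all }a.\]
\end{lemma}

\begin{proof}
Let $\cK=\{x:p_a(x)\le4\lambda\text{ for all }a\}$, and let $X$ be $Z$ conditioned on lying in $\cK$. Fix $a$ and set
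\[F(s)=\PP\bigl(p_a(Z)\le s\ \big|\ p_b(Z)\le4\lambda\text{ for all }b\ne a\bigr).\]
This function is log-concave by Pr\'ekopa's theorem. The Gaussian correlation inequality~\cite{Royen} states that symmetric convex sets are positively correlated under the Gaussian measure. Together with Gaussian concentration, it gives
\[F(4\lambda-1)\ge\PP(p_a(Z)\le3\lambda)\ge1-e^{-2\lambda^2}.\]
So for $0\le\eta\le1$, the concavity of $\log F$ yields
\[\PP(p_a(X)>4\lambda-\eta)\le\log\frac{F(4\lambda)}{F(4\lambda-\eta)}\le\eta\log\frac{F(4\lambda)}{F(4\lambda-1)}\le2\eta e^{-2\lambda^2}.\]
Let $u=sv_i$ with $0<s\le1$. Taking $\eta=p_a(u)$ and summing over $a$, we get $\PP(X+u\notin\cK)\le2s/e$. The correlation inequality also gives $\E|\langle X,u\rangle|\le\E|\langle Z,u\rangle|\le s$. Comparing the density of $X$ at $x$ and at $x+u$, we obtain
\[\dtv(X,X+u)\le\PP(X+u\notin\cK)+\E|\langle X,u\rangle|+\tfrac12\|u\|_2^2\le(1+2/e)s+\tfrac12s^2.\]
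Splitting a translation into many small ones gives $\dtv(X,X+v_i/6)\le(1+2/e)/6<1/3$. Hence every subfamily of the $v_i$ has a signed sum in $36\cK$.

We finish with the halving argument of~\cite{LSV}. By continuity we may assume that all $t_i$ are multiples of $2^{-j}$ for some $j$. Take such signs for the indices at which $2^jt_i$ is odd, and add $\pm2^{-j}$ to these $t_i$ accordingly. All $t_i$ become multiples of $2^{-j+1}$, and $\sum t_iv_i$ moves by an element of $2^{-j}\cdot36\cK$. Iterating proves the lemma.
\end{proof}

\section{Three families cover almost all edges}\label{sec:extract}

Let $\varepsilon\in(0,1/20)$ be a sufficiently small absolute constant. Throughout this section, $G=(V,E)$ is $\Delta$-regular with $\Delta$ large, and $N$ is the least integer such that $N\ge\Delta^\varepsilon$ and $N\equiv3\pmod6$. We only need $\varepsilon$ to satisfy finitely many inequalities of the form $N^c\le\Delta^{c'}$, where $c,c'>0$ are absolute. All implied constants are absolute. We write $\delta=\Delta^{-1/3}$.

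\begin{proposition}\label{prop:extract}
There is an integer $d$, with $d+1$ prime and $(1-12/N)\Delta\le Nd\le\Delta$, such that $G$ contains $N$ edge-disjoint blocks of capacity $d$ with the following properties. They form three circular families, and their union has minimum degree at least $Nd-C_1$, where $C_1$ is an absolute constant.
\end{proposition}

Each vertex may thus waste only a bounded amount of capacity, over all $N$ blocks together. We give each vertex a random type, and the types of the ends of an edge determine which block it may join. In a bipartite graph defined in this way, the sizes of the two sides would fluctuate too much. We therefore leave the side of a few vertices undecided, and decide it afterwards using Lemma~\ref{lem:balance}.

\subsection{Types}

The set of \emph{types} is $\cT=\Z_N^3\times\Z_3$, and $q=|\cT|=3N^3$. A type is written $a=(a_0,a_1,a_2,a_*)$. For $i\in\{0,1,2\}$, two types $a,b$ are \emph{$i$-close} if $a_i-b_i\in\{0,\pm1,\pm2\}$.

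Let $m=(N-1)/2$. We define a symmetric function $\omega$ on $\{-m,\dots,m\}^2$ by
\[\omega(0,\pm1)=\tfrac32,\qquad\omega(1,-1)=\tfrac12,\qquad\omega(m,-m)=2,\]
and $\omega(x,-x')=1$ for all other $x,x'\in\{1,\dots,m\}$ with $|x-x'|\le1$. The remaining values are $0$. Every row of $\omega$ has sum $3$.

The blocks will be indexed by the $N$ pairs $\beta=(i,j)$ with $i\in\{0,1,2\}$ and $0\le j<N/3$. For such a pair, the \emph{position} $\xi(a)$ of a type $a$ is the representative in $\{-m,\dots,m\}$ of $a_i-(3j+1)/2\in\Z_N$. Set
\[K_\beta(a,b)=\omega(\xi(a),\xi(b))\cdot\begin{cases}
1/3&\text{if $a,b$ are $i$-close, and $i'$-close for no $i'\ne i$,}\\
1&\text{if $a,b$ are $i'$-close for no $i'$, and $a_*+b_*=i$,}\\
0&\text{otherwise.}\end{cases}\]
Let $H_\beta$ be the graph on $\cT$ whose edges are the pairs with $K_\beta(a,b)>0$, and let $\kappa=(N-5)^2/N^3$.

\begin{lemma}\label{lem:types}
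The following hold for every $\beta=(i,j)$.
\begin{enumerate}
\item If $ab\in H_\beta$, then $(a_i+b_i)\bmod N\in\{3j,3j+1,3j+2\}$, and $ab$ lies in no other $H_{\beta'}$.
\item On $H_\beta$ we have $1/6\le K_\beta\le1$, and $K_\beta(a,b)=1/2$ if $\xi(a)=0$.
\item Every row of $K_\beta$ has average $\kappa$.
\item The graph $H_\beta$ is connected and not bipartite. The types of position $0$ form an independent set. Deleting them leaves a connected bipartite graph, whose sides are given by the sign of the position.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\omega(x,x')>0$, then $|x+x'|\le1$. This gives the first part of (1) and separates the pairs $\beta$ with the same $i$. An edge shared by two different values of $i$ would be close in no coordinate, and $a_*+b_*$ would equal both values.

For (2), note that $\omega(\xi(a),\xi(b))\notin\{0,1\}$ only happens when $a,b$ are $i$-close.

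For (3), fix $a$. The two coordinates $b_{i'}$ with $i'\ne i$ have $(N-5)^2$ admissible values. For each of them, summing over $b_*$ and then over $b_i$ gives $3$.

For (4), observe that $H_\beta$ is the direct product of a graph on the pairs $(\xi(a),a_*)$ with two copies of a connected non-bipartite graph on $\Z_N$. In the first factor, every vertex of non-zero position reaches position $\pm1$ through positions of decreasing absolute value. Moreover, any two vertices with distinct positions in $\{-1,0,1\}$ are adjacent. So this factor has the properties in (4). They are preserved by a direct product with a connected non-bipartite graph.
\end{proof}

\subsection{Fractional blocks}

Put $k_\beta=K_\beta/\kappa$, so that each row of $k_\beta$ has average $1$. For $x\in\R^E$, the \emph{load} of a vertex $v$ is $\partial x(v)=\frac1\Delta\sum_{e\ni v}x_e$.

\begin{lemma}\label{lem:frac}
There are types $(\tau_v)_{v\in V}$ and vectors $x^\beta\in\R^E$ such that:
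\begin{enumerate}
\item every vertex has $(1+O(\delta))\Delta/q$ neighbors of each type;
\item $x^\beta_{uv}=(1+O(\delta))\,k_\beta(\tau_u,\tau_v)$ for every $\beta$ and every edge $uv$;
\item $|\partial x^\beta(v)-1|\le1/\Delta$ for every $\beta$ and every vertex $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the types independently and uniformly. We fix $\beta$, drop it from the notation, and construct $x$ as an explicit function of the types.

Every random variable below has \emph{bounded degree}: it is a sum of functions that each depend on at most $D_0$ types, for an absolute constant $D_0$. We write $X\prec s$ if $(\E X^2)^{1/2}\le N^{O(1)}s$, and $\E_v$ for the average over $\tau_v$ alone. We use two facts.
\begin{itemize}
\item[(F1)] For $t\ge2$, we have $(\E|X|^t)^{1/t}\le(tq)^{D_0/2}(\E X^2)^{1/2}$. This is hypercontractivity~\cite[Chapter 10]{OD}. In particular, $X\prec s$ and $X'\prec s'$ imply $XX'\prec ss'$.
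\item[(F2)] If $\E_vX_v=0$ for every $v$, then $\E(\sum_vX_v)^2\le D_0\sum_v\E X_v^2$. Indeed, in the orthogonal (Hoeffding) decomposition, the component indexed by a set $S$ of vertices vanishes in $X_v$ unless $v\in S$ and $|S|\le D_0$.
\end{itemize}
Let $n_v(a)$ be the proportion of the neighbors of $v$ that have type $a$. Then $n_v(a)-1/q\prec\Delta^{-1/2}$.

\medskip\noindent\emph{Step 1: correcting errors of mean zero.} The bipartite double cover of $H$ is connected. By solving along one of its spanning trees, we associate linearly to each $Y:\cT\to\R$ of sum zero a function $\Phi[Y]:\cT^2\to\R$ such that
\[\frac1q\sum_a\Phi[Y](b,a)=Y(b),\qquad\sum_b\Phi[Y](b,a)=0,\qquad|\Phi[Y]|\le q^2\max|Y|,\]
and $\Phi[Y](b,a)=0$ unless $ab\in H$.

Let $Z=(Z_v)$ be random variables with $\E_vZ_v=0$ and $Z_v\prec s$. Let $Y_v(b)$ be the value of $Z_v$ when $\tau_v$ is replaced by $b$. Then $Y_v$ has sum zero and does not depend on $\tau_v$, and $Y_v(b)\prec s$. Define
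\[S(Z)_{uv}=\Phi[Y_v](\tau_v,\tau_u)+\Phi[Y_u](\tau_u,\tau_v).\]
We claim that
\begin{equation}\label{eq:star}
S(Z)_{uv}\prec s\qquad\text{and}\qquad\partial S(Z)(v)-Z_v\prec s\Delta^{-1/2}.
\end{equation}
The first bound is clear. The first term of $S(Z)$ contributes $Z_v+\sum_a(n_v(a)-1/q)\Phi[Y_v](\tau_v,a)$ to the load of $v$, and we apply (F1). The second term contributes $\frac1\Delta\sum_{u\sim v}\Phi[Y_u](\tau_u,\tau_v)$. Here the summand of $u$ is annihilated by $\E_u$, and we apply (F2). This proves~\eqref{eq:star}.

Start from $x^0_{uv}=k(\tau_u,\tau_v)$. Its error $Z^0=\partial x^0-1$ satisfies $\E_vZ^0_v=0$ and $Z_v^0\prec\Delta^{-1/2}$. Put $x^1=x^0-S(Z^0)$ and $Z^1=\partial x^1-1$. By~\eqref{eq:star}, $Z^1_v\prec\Delta^{-1}$. This is not yet enough, because of the factor $N^{O(1)}$ hidden in the notation.

\medskip\noindent\emph{Step 2: weighted sums of the errors.} For a deterministic $f\in\R^V$, let $\cE(f)=\sum_{uv\in E}(f_u+f_v)^2$. We claim that
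\begin{equation}\label{eq:energy}
\langle f,Z^1\rangle\prec\cE(f)^{1/2}/\Delta.
\end{equation}
Indeed, with $Y_v$ defined from $Z^0$,
\[\langle f,Z^1\rangle=\frac1\Delta\sum_{uv\in E}(f_u+f_v)(x^0_{uv}-1)-\sum_vW_v,\qquad W_v=\frac1\Delta\sum_{u\sim v}(f_u+f_v)\Phi[Y_v](\tau_v,\tau_u).\]
The variables $x^0_{uv}-1$ are pairwise orthogonal, which handles the first sum. For the second, $\E_vW_v=0$, and the Cauchy--Schwarz inequality gives $W_v\prec\Delta^{-1}(\sum_{u\sim v}(f_u+f_v)^2)^{1/2}$. So (F2) yields~\eqref{eq:energy}.

\medskip\noindent\emph{Step 3: diffusing the errors.} Let $A$ be the adjacency matrix of $G$ divided by $\Delta$, and let $T=\lceil\Delta^{1/3}\rceil$. Set
\[F=\Bigl(\frac{I-A}2\Bigr)^T,\qquad R=\frac12\sum_{t=0}^{T-1}\Bigl(\frac{I-A}2\Bigr)^t,\qquad\text{so that}\quad I-(I+A)R=F.\]
Let $f$ be the row of $F$ indexed by $v$, and let $\pi$ be the spectral measure of $A$ at $v$. Then
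\[\cE(f)=\Delta\langle f,(I+A)f\rangle=\Delta\int(1+s)\Bigl(\frac{1-s}2\Bigr)^{2T}d\pi(s).\]
Since $G$ is simple, $\int s^2d\pi=1/\Delta$, so $\pi([-1,-\frac12])\le4/\Delta$. The integrand is at most $1/T$ on $[-1,1]$, and at most $2(3/4)^{2T}$ on $[-\frac12,1]$. Hence $\cE(f)=O(1/T)$.

To limit dependencies, let $R'$ be obtained from $R$ by setting to zero all entries of absolute value less than $\Delta^{-3}$. The matrix $R$ is symmetric and its rows have $\ell_1$-norm at most $T$. Therefore $R'$ has at most $\Delta^4$ non-zero entries in each row and column, and the rows of $R-R'$ have squared $\ell_2$-norm at most $T\Delta^{-3}$. As $\cE(g)\le2\Delta\|g\|_2^2$ for all $g$, the rows of $I-(I+A)R'$ still satisfy $\cE=O(1/T)$. Put $\alpha=R'Z^1$. Using~\eqref{eq:energy}, we get
\begin{equation}\label{eq:alpha}
\alpha_v\prec\Delta^{-2/3}\qquad\text{and}\qquad\bigl(Z^1-(I+A)\alpha\bigr)_v\prec\Delta^{-7/6}.
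\end{equation}

Write $\alpha=\bar\alpha+\tilde\alpha$ with $\bar\alpha_v=\E_v\alpha_v$, and define
\[y_{uv}=x^0_{uv}(\bar\alpha_u+\bar\alpha_v),\qquad x=x^1-y-S(\tilde\alpha).\]
We have
\[\partial y(v)=\bar\alpha_v+(A\alpha)_v+\bar\alpha_vZ_v^0-(A\tilde\alpha)_v+\frac1\Delta\sum_{u\sim v}(x^0_{uv}-1)\bar\alpha_u.\]
The last three terms are $\prec\Delta^{-7/6}$, the first of them by (F1) and the other two by (F2). By~\eqref{eq:star}, we also have $\partial S(\tilde\alpha)(v)-\tilde\alpha_v\prec\Delta^{-7/6}$. Combining this with~\eqref{eq:alpha}, we obtain
\[\partial x(v)-1\prec\Delta^{-7/6}\qquad\text{and}\qquad x_e-x_e^0\prec\Delta^{-1/2}.\]
Moreover $x_e=0$ whenever $x_e^0=0$, and otherwise $x_e^0\ge1$.

\medskip\noindent\emph{Step 4: choosing the types.} For all $\beta$, $v$, $a$ and $e$, consider the bad events
\[|n_v(a)-1/q|>\Delta^{-2/5},\qquad|x_e-x^0_e|>\Delta^{-2/5},\qquad|\partial x(v)-1|>\Delta^{-1}.\]
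If $\varepsilon$ is small enough, (F1) and Markov's inequality bound the probability of each by $O_t(\Delta^{-t/20})$, for any fixed $t$. Each event depends on at most $\Delta^{10}$ types, and each type affects at most $\Delta^{10}$ events. With $t=500$, the Lov\'asz Local Lemma provides types for which no bad event occurs. These types satisfy (1)--(3).
\end{proof}

\subsection{Making the blocks bipartite}

We fix the types and vectors of Lemma~\ref{lem:frac}. Define symmetric weights by $\rho_\beta(u,u)=1$, by $\rho_\beta(u,v)=k_\beta(\tau_u,\tau_v)/\Delta$ for $uv\in E$, and by $\rho_\beta(u,v)=0$ otherwise. Note that $\sum_v\rho_\beta(u,v)\le3$.

\begin{lemma}\label{lem:switch}
There are non-negative vectors $\hat x^\beta\in\R^E$, each supported on a bipartite graph, such that $\hat x^\beta_{uv}\le3k_\beta(\tau_u,\tau_v)$ and $\kappa\hat x^\beta_{uv}\le1+O(\delta)$ for every edge $uv$, and
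\begin{equation}\label{eq:total}
\sum_\beta\sum_v\rho_\beta(u,v)\,|\partial\hat x^\beta(v)-1|=O(N/\Delta)\qquad\text{for every vertex }u.
\end{equation}
\end{lemma}

\begin{proof}
We first work with a single $\beta$ and omit it. A vertex is a \emph{switch} if its type has position $0$. Let $U$ be the set of the other vertices, and for $u\in U$ let $s_u\in\{\pm1\}$ be the sign of its position.

\medskip\noindent\emph{Step 1: choosing a side.} No edge of positive weight joins two switches. Rescale the edges at each switch to make its load exactly $1$. All loads remain $1+O(1/\Delta)$. By Lemma~\ref{lem:frac}, the weights at a switch $v$ can be written
\[x_{uv}=\Delta\bigl(t_v\nu_v^+(u)+(1-t_v)\nu_v^-(u)\bigr),\qquad t_v=\tfrac12+O(\delta),\]
where $\nu_v^+$ and $\nu_v^-$ are probability vectors on the positive and negative vertices of $U$ respectively, with entries $O(N/\Delta)$. Put $\nu_v=\nu_v^++\nu_v^-$.

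We will replace each $t_v$ by some $t'_v\in\{0,1\}$. This makes the support bipartite and keeps the loads of the switches. It multiplies the weights at a switch by at most $2+O(\delta)$, which is acceptable since $K=1/2$ on these edges. The load of $u\in U$ changes by $s_ug(u)$, where
\[g=\sum_{v\text{ switch}}(t_v'-t_v)\nu_v.\]

\medskip\noindent\emph{Step 2: a random walk on $U$.} Let $Q$ be the symmetric stochastic matrix on $U$ with $Q_{uv}=k(\tau_u,\tau_v)/(2\Delta)$ for $uv\in E$, and with no other non-zero entry off the diagonal. In each row of $k$, the types of position $0$ carry at most half of the sum. Hence $1/3\le Q_{uu}\le4/5$. Let $L=2q^4$. We claim that
\begin{equation}\label{eq:mix}
\text{every entry of $Q^L$ is at most $6/\Delta$.}
\end{equation}
Consider the chain on the types of non-zero position that moves from $a$ to $b\ne a$ with probability $k(a,b)/(2q)$. It is lazy, symmetric and irreducible, and its non-zero transition probabilities are at least $1/(2q)$. Its spectral gap is therefore $\Omega(q^{-3})$. By Lemma~\ref{lem:frac}(1), it can be coupled with the type of the $Q$-walk, with failure probability $O(\delta)$ at each step. Since $L\delta=o(1/q)$, at any time $t\in[L/2,L]$ the $Q$-walk has any given type with probability at most $2/q$. For these times, its distribution $\pi_t$ satisfies
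\[\pi_{t+1}(u)\le\frac45\pi_t(u)+\sum_a\frac2q\cdot\frac{k(a,\tau_u)}{2\Delta}=\frac45\pi_t(u)+\frac1\Delta.\]
Thus $\pi_L(u)\le5/\Delta+(4/5)^{L/2}$, which proves~\eqref{eq:mix}. In particular, $\|Q^L\nu\|_2^2\le6/\Delta$ for every probability vector $\nu$.

\medskip\noindent\emph{Step 3: rounding all blocks together.} Consider the Euclidean space of all families $(y_\beta,w_\beta)_\beta$ with $y_\beta,w_\beta\in\R^{U_\beta}$. To each $\beta$ and each switch $v$ for $\beta$, associate the vector whose only non-zero components are
\[y_\beta=\sqrt{\Delta/N}\,\nu_v,\qquad w_\beta=\sqrt\Delta\,Q_\beta^L\nu_v.\]
It has norm $O(1)$. As seminorms, take the absolute values of all coordinates and, for each $u\in V$,
\[p_u=\frac1{\sqrt N}\sum_\beta\sum_{v\in U_\beta}\rho_\beta(u,v)\,\bigl|\sqrt\Delta\,(Q_\beta^Lw_\beta)(v)\bigr|.\]
Each expression inside an absolute value is a linear form in $w_\beta$ of norm at most $\sqrt6$. So $p_u$ has Gaussian mean $O(\sqrt N)$, and $p_u=O(N^{-1/2}\sum_\beta\|w_\beta\|_2)=O(\|w\|_2)$. At the vector of any switch, the sum of all our seminorms is $O(\Delta)$, because $Q_\beta$ preserves total mass and $\rho_\beta$ is symmetric. This is much smaller than $e^N$.

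After dividing the vectors and the seminorms by absolute constants, we can apply Lemma~\ref{lem:balance} with $\lambda=\sqrt N$. We obtain values $t'_v$, for all $\beta$ simultaneously, such that
\begin{equation}\label{eq:g}
\|g_\beta\|_\infty=O(N/\sqrt\Delta)\qquad\text{and}\qquad\sum_\beta\sum_{v\in U_\beta}\rho_\beta(u,v)\,|(Q_\beta^{2L}g_\beta)(v)|=O(N/\Delta)
\end{equation}
for every $\beta$ and every $u$.

\medskip\noindent\emph{Step 4: restoring the loads.} For each $\beta$, replace $t$ by $t'$ and put $h=\sum_{t<2L}Q^tg$. Then subtract
\[\tfrac12k(\tau_u,\tau_v)\bigl(s_uh(u)+s_vh(v)\bigr)\]
from the weight of each edge $uv$ inside $U$. Let $\hat x$ be the result. By~\eqref{eq:g}, $\|h\|_\infty\le2L\|g\|_\infty\le\delta$. So the weights inside $U$ are still $(1+O(\delta))k(\tau_u,\tau_v)$, and all required bounds on individual edges hold.

We have $s_v=-s_u$ on each modified edge. The subtraction therefore lowers the load of $u\in U$ by
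\[s_u\bigl((I-Q)h\bigr)(u)=s_u(g-Q^{2L}g)(u).\]
Hence $\partial\hat x(u)=1+s_u(Q^{2L}g)(u)+O(1/\Delta)$, and~\eqref{eq:total} follows from~\eqref{eq:g}.
\end{proof}

\subsection{Integral blocks}

\begin{proof}[Proof of Proposition~\ref{prop:extract}]
For large $x$, the interval $[x-x^{0.6},x]$ contains a prime~\cite{BHP}. So we can choose $d$ with $d+1$ prime and
\[(1-2/N)\kappa\Delta\le d\le(1-1/N)\kappa\Delta.\]
Since $N\kappa=(1-5/N)^2$, we have $(1-12/N)\Delta\le Nd\le\Delta$. Define
\[y_{uv}^\beta=\frac d\Delta\cdot\frac{\hat x^\beta_{uv}}{\max\{1,\partial\hat x^\beta(u),\partial\hat x^\beta(v)\}}.\]
These weights are at most $(1-1/N)(1+O(\delta))\le1$. The weighted degree of a vertex $u$ in $y^\beta$ is at most $d$. As $\hat x^\beta_{uv}/\Delta\le3\rho_\beta(u,v)$, it falls short of $d$ by
\[O\Bigl(d\sum_v\rho_\beta(u,v)\,|\partial\hat x^\beta(v)-1|\Bigr).\]
By~\eqref{eq:total}, the sum of these shortfalls over all $\beta$ is $O(dN/\Delta)=O(1)$.

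The supports of the $y^\beta$ are bipartite, and they are edge-disjoint by Lemma~\ref{lem:types}(1). Lemma~\ref{lem:flow} turns them into blocks of capacity $d$ whose union has minimum degree $Nd-O(1)$. Again by Lemma~\ref{lem:types}(1), the blocks with a given index $i$ form a circular family, in which the label of $v$ is the $i$-th coordinate of $\tau_v$.
\end{proof}

\section{Absorbing argument}\label{sec:absorb}

Each application of Proposition~\ref{prop:extract} costs a constant number of colors, so we can only afford boundedly many. They leave a graph whose degree is a small power of $\Delta$. We complete this graph into one more circular family by borrowing edges from a block.

\subsection{The remaining edges}

\begin{lemma}\label{lem:absorb}
Fix $c\ge0$ and let $\Delta$ be large. Let $D\le\Delta^{1/20}$, $\Delta^{0.9}\le d\le\Delta$ and $M=\lceil\Delta^{1/8}\rceil$. Let $R$ and $B$ be edge-disjoint subgraphs of a simple graph, with all degrees in $[D-c,D]$ and in $[d-c,d]$ respectively. Then there is $B'\subseteq B$ such that $R\cup B'$ has minimum degree at least $M-O_c(1)$ and is the union of a circular family of $M$ blocks of capacity $1$.
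\end{lemma}

\begin{proof}
Call two distinct vertices \emph{rivals} if their distance in $R$ is at most $2$. Each vertex has at most $D^2$ rivals. Give every vertex $v$ a sequence of $400$ independent uniform elements of $\{0,\dots,M-1\}$. Let $\theta_v$ be the first of them that appears in the sequence of no rival. If there is none, we say that $v$ \emph{fails} and let $\theta_v$ be its first element. A vertex fails with probability at most $(400D^2/M)^{400}=O(\Delta^{-10})$. A vertex that does not fail has a label different from those of all its rivals.

For labels $a\ne b$, let $V_{ab}$ be the set of vertices that have label $a$ and no $R$-neighbor of label $b$. The distribution of $\theta$ is invariant under permutations of the labels. Hence, for every vertex $u$,
\[\PP(u\in V_{ab})=\frac1M\Bigl(1-\frac{d_R(u)}{M-1}\Bigr)+O(\Delta^{-9}).\]
Let $Y_{vab}$ be the number of $B$-neighbors of $v$ in $V_{ab}$. Its expectation is $(1+O_c(1/M))\gamma$, where
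\[\gamma=\frac dM\Bigl(1-\frac D{M-1}\Bigr)\ge\frac d{2M}.\]
Whether $u\in V_{ab}$ depends only on the sequences within distance $3$ of $u$ in $R$. So each sequence affects $Y_{vab}$ by at most $(D+1)^3$, and these effects sum to at most $d(D+1)^3$. McDiarmid's inequality gives
\[\PP\bigl(|Y_{vab}-\E Y_{vab}|>d/M^2\bigr)\le2\exp\Bigl(-\frac{2d}{M^4(D+1)^6}\Bigr)=\exp(-\Omega(\Delta^{0.1})).\]
Each of these deviation and failure events depends on at most $\Delta^2$ sequences, and each sequence affects at most $\Delta^2$ events. By the Local Lemma, we may assume that no vertex fails and that $Y_{vab}=(1+O_c(1/M))\gamma$ for all $v,a,b$.

For each pair $\{a,b\}$, let $B_{ab}$ consist of the edges of $B$ between $V_{ab}$ and $V_{ba}$. These graphs are bipartite and edge-disjoint. Each vertex of $V_{ab}\cup V_{ba}$ has degree $(1+O_c(1/M))\gamma$ in $B_{ab}$. A suitable constant weight on the edges therefore gives all these vertices a weighted degree between $1-O_c(1/M)$ and $1$. A vertex $v$ belongs to exactly $M-1-d_R(v)$ of the sets $V_{ab}$. By Lemma~\ref{lem:flow}, we can choose a matching in each $B_{ab}$ so that their union $B'$ satisfies $d_{B'}(v)\ge M-d_R(v)-O_c(1)$ for every $v$.

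In $R\cup B'$, the neighbors of any vertex have pairwise distinct labels. So for each $s$, the edges $uv$ with $\theta_u+\theta_v\equiv s\pmod M$ form a matching. These $M$ matchings are the required circular family.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:decomp}}

If $\Delta$ is bounded, split the edges greedily into at most $2\Delta$ matchings, each forming a family of its own. So we assume that $\Delta$ is large. A graph of maximum degree at most $D$ is an induced subgraph of a $D$-regular simple graph, and blocks and circular families can be restricted to induced subgraphs. In particular we may assume that $G$ is $\Delta$-regular.

We construct graphs $G_i$ with all degrees in $[D_i-iC_1,D_i]$, starting from $G_0=G$ and $D_0=\Delta$. As long as $D_i>\Delta^{1/20}$, we proceed as follows. Embed $G_i$ as an induced subgraph of a $D_i$-regular graph, apply Proposition~\ref{prop:extract}, and restrict the blocks to $G_i$. Let $r_i$ be their total capacity, and let $G_{i+1}$ consist of the uncovered edges of $G_i$. Its degrees lie between $D_i-iC_1-r_i$ and
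\[D_{i+1}=D_i-r_i+C_1\le12D_i^{1-\varepsilon}+C_1\le D_i^{1-\varepsilon/2}.\]
The process therefore stops after $n=O(1)$ steps. Put $R=G_n$ and $D=D_n\le\Delta^{1/20}$. The edges outside $R$ are partitioned into prime blocks that form $3n$ circular families and have total capacity $\Delta-D+nC_1$.

Let $B$ be a block from the first step, and let $d\ge\Delta^{0.9}$ be its capacity. The degrees of $B$ lie in $[d-C_1,d]$, since no vertex wastes more than $C_1$ in that step. Remove $B$ from its family and apply Lemma~\ref{lem:absorb} to $R$ and $B$. This covers $R\cup B'$ by one circular family of prime blocks, of total capacity $M$.

It remains to cover the bipartite graph $B\setminus B'$. Its maximum degree is at most some even integer $d'=d-M+D+O(1)$, and $d'$ is large. By Vinogradov's three primes theorem, $d'=(p_1-1)+(p_2-1)+(p_3-1)$ for some primes $p_1,p_2,p_3$. By K\H{o}nig's theorem, $B\setminus B'$ splits into three blocks with these capacities, and we make each of them a family.

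We have used $3n+4$ circular families, and the total capacity is
\[(\Delta-D+nC_1)-d+M+d'=\Delta+O(1).\]
This completes the proof of Theorem~\ref{thm:decomp}, and hence of Theorem~\ref{thm:main}.\qed

\section{Conclusion}

Our proof replaces a question about arbitrary lists by a decomposition problem in which no list appears. Two features keep the loss bounded. A circular family is paid for once, whatever its number of blocks. And the sides of all the blocks are balanced in a single rounding step, whose error does not depend on the order of the graph.

We made no attempt to optimize $C$. Reaching $C=1$, even for large $\Delta$, would need a new idea, since Theorem~\ref{thm:algebra} charges for every circular family. For multigraphs, it is natural to ask whether $\chi'_\ell-\chi'$ is bounded independently of the multiplicity. Theorem~\ref{thm:algebra} applies to them unchanged, so a version of Theorem~\ref{thm:decomp} with total capacity $\chi'+O(1)$ would answer this question.

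\end{document}
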